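\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Log}{Log}

\title[Macdonald theory for Kac-Moody root systems]
{Harish-Chandra series and Macdonald polynomials for Kac-Moody root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $q,t$-Harish-Chandra series of a reduced root system is written as an
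ordered product, over the positive rational numbers, of copies of one explicit
function. This product exists for every symmetrizable Kac-Moody algebra and
gives Macdonald polynomials in that generality. We prove their Weyl group
invariance, difference equations, duality and evaluation formula. They
degenerate to the Weyl-Kac characters, to the Hall-Littlewood and Jack functions,
and to the Poincar\'e polynomials of quiver varieties. In the affine $ADE$ types
we obtain a $q,t$-denominator identity in product form.
\end{abstract}

\maketitle
{\small\centerline{{\bf MSC} (2020): 17B67, 33D52, 33D67, 33D80, 05E05}}
\tableofcontents

\setcounter{section}{-1}
\section{\sc Introduction}

We extend the symmetric Macdonald polynomials to \emph{all symmetrizable
Kac-Moody algebras}, together with their commuting difference operators, the
duality and the evaluation formula. The construction is a closed formula, which
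seems to be new even for finite root systems. For a symmetric Cartan matrix it
reads
\begin{equation}\label{intro}
P_\la=\prod_{\al>0}\frac{(te^{-\al};q)_\infty}{(e^{-\al};q)_\infty}\
\Biggl(\prod_{r\in\Q_{>0}}\ \prod_{\al>0}
\frac{(tZ_r^\al;q)_\infty\,(qt^{-1}Z_r^\al;q)_\infty}
{(Z_r^\al;q)_\infty\,(qZ_r^\al;q)_\infty}\Biggr)(e^\la).
\end{equation}
The roots are counted with multiplicities and $r$ increases from left to right.
For $r=b/a$ in lowest terms,
$$
Z_r^\al(e^\eta)=q^{b(\eta,\al)-ab(\al,\al)/2}\,t^{b\hgt\al}\,e^{\eta-a\al}.
$$

The starting point is Cherednik's Harish-Chandra theory of global functions
\cite{Ch5}; see Stokman \cite{St1} for the symmetric case. That theory works
with series $\Xi(X,\La)$ which become the polynomials at special $\La$. Its
main tools are the $q,t$-analogue $\si$ of the $c$-function, which is the first
product in (\ref{intro}), and the symmetry $X\leftrightarrow\La$. The series are
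explicit for $A_1$ and, in the symmetric setting, for $GL_n$ \cite{NS,BFS}; see
\cite[\S1.3]{St2}. In general, their existence and symmetry come from double
affine Hecke algebras (DAHA), and the finiteness of the Weyl group $W$ is used
throughout. We go in the opposite direction. The series is defined by a product
for which $X\leftrightarrow\La$ is evident, and the $W$-invariance is proved
afterwards, for one simple reflection at a time. It then does not matter whether
$W$ is finite.
\smallskip

For infinite $W$, two-parameter functions have been studied in the affine case.
Etingof and Kirillov \cite{EK} defined affine Jack polynomials and, for
$\widehat{\mathfrak{sl}}_n$, affine Macdonald polynomials. Denominator and
evaluation conjectures for the latter were stated in \cite{RSV}. Cherednik
\cite{Ch3} constructed difference-elliptic operators for root systems. Shiraishi
\cite{Sh} introduced an explicit series of affine type $A$ and conjectured its
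duality.

For general Kac-Moody algebras we know only of theories with at most one
parameter. Besides the Weyl-Kac characters, there are the Hall-Littlewood
functions \cite{Vi}, which describe the $p$-adic spherical functions
\cite{BKP,BGR}, and Hausel's series for the Betti numbers of Nakajima quiver
varieties \cite{Ha}. Theorem \ref{LIM} shows that they are the cases $t=q$,
$q=0$ and $t=0$ of (\ref{intro}).

The main result is Theorem \ref{MAIN}. It contains Kac-Moody versions of
Macdonald's duality and evaluation conjectures and of the difference
Macdonald-Mehta identity, which Cherednik proved for finite root systems
\cite{Ch2,Ch4}. The evaluation formula involves $P_0$, which need not be $1$
when $W$ is infinite. Theorem \ref{AFF} computes $P_0$ for the affine types
$A,D,E$.
\smallskip

Several ideas are borrowed. Products ordered by slope come from the
wall-crossing theory of Kontsevich and Soibelman, and we use their
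admissibility theorem \cite{KS}. In rank one, our product is a form of
Bousseau's quantum scattering diagram for the once-punctured torus \cite{Bo}.
Theorem \ref{A1}(ii) corresponds to his description of its skein algebra; we
give a direct proof. Slopes also appear in the elliptic Hall algebra approach to
type $A$ \cite{SV}. The formula was suggested by reading the Macdonald-Mehta
identity as an equation for the Harish-Chandra series; compare \cite{CE} and the
operator $\cT$ of \cite{LNS}.

The paper has the following limits. We work in the twisted setting of
\cite{Ch5} and only with symmetric polynomials. We do not obtain a norm formula,
or a closed form of $P_0$ beyond the finite and affine $ADE$ types. In
indefinite types, the similar correction factor of the $p$-adic theory is already
complicated \cite{MPW}. We also do not compare our functions of affine type $A$
with the Macdonald functions of \cite{EK,Sh}.

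\section{\sc The case of $A_1$}

All calculations with special functions take place in rank one, so we treat it
first. Let $(z;q)_n=\prod_{j=0}^{n-1}(1-q^jz)$. Define the power series
\begin{align}
\si(z)&=\frac{(tz;q)_\infty}{(z;q)_\infty}
=\exp\sum_{n\ge1}\frac{1-t^n}{1-q^n}\,\frac{z^n}{n}
=\sum_{j\ge0}\frac{(t;q)_j}{(q;q)_j}z^j,\label{sigma}\\
\De(z)&=\frac{(tz;q)_\infty(qz/t;q)_\infty}{(z;q)_\infty(qz;q)_\infty}
=\exp\sum_{n\ge1}\frac{(1-t^n)(1-q^nt^{-n})}{1-q^n}\,\frac{z^n}{n}.
\label{Delta}
\end{align}

Let $vu=q^{-1/2}uv$. Put $U_{m,n}=q^{-mn/4}u^mv^n$, $x=u^2$ and $y=v^2$. Then
$$
U_{m,n}U_{m',n'}=q^{(mn'-nm')/4}\,U_{m+m',\,n+n'}.
$$
We work in the algebra of series in the $U_{m,n}$ with $m,n$ bounded below. It
has two endomorphisms $\tau_\pm$ and an anti-involution $\varphi$:
$$
\tau_+(U_{m,n})=U_{m+n,n},\qquad \tau_-(U_{m,n})=U_{m,m+n},\qquad
\varphi(U_{m,n})=U_{n,m}.
$$
We write $\Ad(g)(h)=ghg^{-1}$.

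A \emph{slope} is a fraction $r=b/a\in[0,\infty]$ with coprime $a,b\ge0$. Set
\begin{equation}\label{Pi1}
\Pi=\prod_{0<b/a<\infty}\De\bigl(U_{a,b}^2\bigr),
\end{equation}
with the slopes increasing from left to right. Only finitely many factors
contribute to any given monomial. The partial products are denoted by
$\Pi_{<r}$, $\Pi_{\le r}$, $\Pi_{>r}$.

Let $v$ act on the functions of $u$ by $v(u^m)=t^{1/2}q^{-m/2}u^m$. The
Macdonald operator
$$
D=\frac{1-tx}{1-x}\,v^{-1}+\frac{1-x/t}{1-x}\,v
$$
commutes with $u\mapsto u^{-1}$ and preserves the symmetric Laurent
polynomials. The same then holds for the whole algebra $\cS$ generated by $D$
and $u+u^{-1}$. Its elements are regarded as series by expanding their
coefficients at $x=0$.

\begin{theorem}\label{A1}
(i) {\sf Product formula.} We have $\si(x)\Pi=\sum_{j\ge0}x^jc_j(y)$, where
\begin{equation}\label{cj}
c_j(y)=\prod_{i=1}^j\frac{(1-tq^{i-1})(1-q^{1-i}y/t)}{(1-q^i)(1-q^{-i}y)}.
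\end{equation}

(ii) {\sf All slopes.} For every slope $r=b/a\in[0,\infty]$, the element
$$
D_r=\Ad\bigl(\si(x)\Pi_{<r}\bigr)\bigl(U_{a,b}+U_{a,b}^{-1}\bigr)
$$
belongs to $\cS$.
\end{theorem}

\begin{proof}
For $F=\sum_jx^jc_j(y)$, the equation $DF=F(v+v^{-1})$ means that
$$
(1-q^j)(1-q^{-j}y)\,c_j=(1-tq^{j-1})(1-q^{1-j}y/t)\,c_{j-1}.
$$
So (\ref{cj}) is its only solution with $c_0=1$. Put $H=\si(x)^{-1}F$ for this
solution. Let $w=U_{1,1}$ and
$$
A=u+u^{-1},\qquad B=v^{-1}+\De(x)^{-1}v\,\De(x),\qquad
C=w^{-1}+\De(x)^{-1}w\,\De(x).
$$
Then $C=\tau_+(B)$. Also $B=\si(x)^{-1}D\si(x)$, because both sides equal
$$
v^{-1}+\frac{(1-x/t)(1-tx/q)}{(1-x)(1-x/q)}\,v.
$$
Thus $H$ is the unique power series in $x,y$ such that
\begin{equation}\label{Heq}
BH=H(v+v^{-1}),\qquad H\equiv1\bmod x.
\end{equation}

{\sf Self-duality.} Let $\dagger$ be the substitution $t\mapsto q/t$. It fixes
$B$, so $H^\dagger=H$. By (\ref{cj}),
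$c_j(y)\si^\dagger(y)=\frac{(t;q)_j}{(q;q)_j}\si^\dagger(q^{-j}y)$. Hence, as in
Heine's transformation,
$$
\si(x)\,H\,\si^\dagger(y)=\sum_{j,l\ge0}
\frac{(t;q)_j\,(q/t;q)_l}{(q;q)_j\,(q;q)_l}\,q^{-jl}x^jy^l .
$$
This shows that $H-1$ is divisible by $xy$. The right-hand side is fixed by the
composition of $\varphi$ and $\dagger$, so $\varphi(H)=H$. Applying $\varphi$ to
(\ref{Heq}), we obtain
\begin{equation}\label{Hdual}
H^{-1}AH=u^{-1}+\De(y)\,u\,\De(y)^{-1}.
\end{equation}

{\sf The functional equation.} Define
$$
\{f,g\}=\frac{q^{1/4}gf-q^{-1/4}fg}{q^{1/2}-q^{-1/2}}.
$$
Then $\{U_{m,n},U_{m',n'}\}$ equals $U_{m+m',n+n'}$ if $mn'-nm'=-1$, and it
vanishes if $mn'-nm'=1$. Since $A$ commutes with $\De(x)$, it follows that
\begin{equation}\label{skein}
\{A,C\}=B,\qquad \{B,A\}=C.
\end{equation}
Put $g=\tau_+(H)\De(w^2)$. The images of (\ref{Heq}) and (\ref{Hdual}) under
$\tau_+$ give
$$
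g^{-1}Cg=w+w^{-1},\qquad g^{-1}Ag=u+\De(w^2)^{-1}u^{-1}\De(w^2).
$$
Therefore
$$
g^{-1}Bg=\{g^{-1}Ag,\,g^{-1}Cg\}=v^{-1}+\De(w^2)^{-1}v\,\De(w^2)=\tau_-(B).
$$
So $g\,\tau_-(H)$ satisfies (\ref{Heq}), and by uniqueness
\begin{equation}\label{farey}
H=\tau_+(H)\,\De(w^2)\,\tau_-(H).
\end{equation}
The product $\Pi$ satisfies (\ref{farey}) too, since $\tau_+(\Pi)=\Pi_{<1}$ and
$\tau_-(\Pi)=\Pi_{>1}$. The maps $\tau_\pm$ raise the degree of each monomial
divisible by $xy$. Hence (\ref{farey}) has only one solution congruent to $1$
modulo $xy$. Thus $H=\Pi$, which is (i).
\smallskip

We now have $D_0=A$ and $D_\infty=D$. Let $M$ be a word in $\tau_\pm$. It sends
the slopes $0<1<\infty$ to some slopes $r<r''<r'$, and
$$
\Pi_{<r'}=\Pi_{\le r}\,M(\Pi),\qquad \Pi_{<r''}=\Pi_{\le r}\,M\tau_+(\Pi).
$$
So the homomorphism $\Ad(\si(x)\Pi_{\le r})\circ M$ sends $A,C,B$ to
$D_r,D_{r''},D_{r'}$. By (\ref{skein}), $D_{r''}=\{D_{r'},D_r\}$. Here $r''$ is
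the mediant of $r$ and $r'$. Every positive rational number is reached from
$0,\infty$ by such steps, which proves (ii).
\end{proof}

For $n\in\Z_+$, the operator $y$ multiplies $u^{-n}$ by $tq^n$. Part (i) gives
\begin{equation}\label{rogers}
\si(x)\Pi\,(u^{-n})=\frac{(q;q)_n}{(t;q)_n}\sum_{j=0}^n
\frac{(t;q)_j(t;q)_{n-j}}{(q;q)_j(q;q)_{n-j}}\,u^{2j-n}.
\end{equation}
This is the Rogers polynomial. It is symmetric under $u\mapsto u^{-1}$.

\section{\sc General theory}

Fix a symmetrizable Kac-Moody algebra \cite{Ka}. Its simple roots
$\al_1,\dots,\al_n$ are linearly independent in a rational vector space $V$ with
a $W$-invariant form. We scale the form so that $\nu_\al=(\al,\al)/2$ is a
positive integer for every real root, and equals $1$ if the Cartan matrix is
symmetric. For imaginary roots put $\nu_\al=1$. Let $\al^\vee=\al/\nu_\al$ and
$q_\al=q^{\nu_\al}$.

Let $P$ be the set of $\la\in V$ with all $(\la,\al_i^\vee)\in\Z$, and let $P_+$
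be its dominant part. Put $Q_+=\sum_i\Z_+\al_i$, and write $\eta\le\la$ if
$\la-\eta\in Q_+$. \emph{Sums and products over $\al>0$ count each positive root
with its multiplicity.}

Choose $t_\al$ from a finite set of indeterminates so that
$t_{w(\al)}=t_\al$. Let $K$ be the field generated by the rational powers of $q$
and the $t_\al$, completed with respect to the lowest total degree $\ord$ in the
$t_\al$. Fix a homomorphism $\be\mapsto\varrho^\be$ from $V$ to the monomials in
the $t_\al$ such that $\varrho^{\al_i}=t_{\al_i}$. In the usual notation
$t_\al=q_\al^{k_\al}$, this is $\varrho^\be=q^{(\rho_k,\be)}$. The function
$\hgt\be=\ord\varrho^\be$ extends the height.

Let $\cE$ be the ring of formal sums $f=\sum_\eta f(\eta)e^\eta$ over $K$ that
are supported in finite unions of sets $\la-Q_+$. Let $\cE^W$ consist of those
supported in $P$ with $f(w\eta)=f(\eta)$ for $w\in W$. The maximal elements of
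the support of $f\in\cE^W$ are dominant. The orbit sums $m_\la$, $\la\in P_+$,
belong to $\cE^W$.
\smallskip

{\sf The product.} For $\be\in V$, define the operators
$$
X^\be e^\eta=e^{\eta-\be},\qquad T_\be\, e^\eta=q^{(\be,\eta)}e^\eta,\qquad
Y^\be=\varrho^\be\, T_\be.
$$
We identify $X^\be$ with $e^{-\be}$. One has
$Y^\be X^\al=q^{-(\al,\be)}X^\al Y^\be$. Consider the algebra of series
$\sum c_{\al\be}X^\al Y^\be$ supported in finitely many translates of
$Q_+\times Q_+$. It has the anti-involution $\varphi(X^\al Y^\be)=X^\be Y^\al$.
Call a series \emph{bounded} if $\ord c_{\al\be}$ is bounded below for each
fixed $\al$. The bounded series form a subalgebra, and it acts in $\cE$ because
$\ord\varrho^\be\to\infty$.

For a slope $r=b/a$, put
$$
Z_r^\be=q^{-ab(\be,\be)/2}X^{a\be}Y^{b\be},\quad\text{so that}\quad
Z_r^\be Z_r^{\be'}=Z_r^{\be+\be'}.
$$
Given $f\in\cE$, we obtain $f(Z_r)$ by replacing each $X^\be$ with $Z_r^\be$. In
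particular, $Z_0=X$ and $Z_\infty=Y$.

Let $\si_\al,\De_\al$ be the series (\ref{sigma}), (\ref{Delta}) for
$q_\al,t_\al$. From now on,
\begin{equation}\label{defP}
\begin{gathered}
\si=\prod_{\al>0}\si_\al(X^\al),\qquad
\De=\prod_{\al>0}\De_\al(X^\al)=\sum_{\be\in Q_+}d_\be X^\be,\\
\Pi=\prod_{0<r<\infty}\De(Z_r),\qquad P_\la=\si\,\Pi\,(e^\la).
\end{gathered}
\end{equation}
The slopes again increase from left to right. Since $\ord d_\be\ge-\hgt\be$, the
coefficients of $\Pi^{\pm1}$ satisfy
\begin{equation}\label{bound}
\ord c_{\al\be}\ge-\min(\hgt\al,\hgt\be).
\end{equation}
So $\Pi^{\pm1}$ is bounded, and $P_\la=e^\la+\cdots$ is well defined, with
coefficients of nonnegative order. We call $P_\la$ $(\la\in P_+)$ the
\emph{Macdonald polynomials}, although they are generally infinite sums, as the
characters are.

Let $\Pi(X,\La)$ be the commutative series obtained from $\Pi$ by
$X^\al Y^\be\mapsto X^\al\La^\be$. The \emph{Harish-Chandra series} is
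$\Xi(X,\La)=\si\,\Pi(X,\La)$. The map $\varphi$ sends $Z_r$ to $Z_{1/r}$ and
reverses products. Therefore
$$
\Pi(X,\La)=\Pi(\La,X).
$$

{\sf The Gaussian.} Put $\ga(e^\eta)=\ga_\eta e^\eta$, where
$\ga_\eta=q^{-(\eta,\eta)/2}\varrho^{-\eta}$. Then
\begin{equation}\label{Zgamma}
Z_r^\be=\ga^{r}X^{a\be}\ga^{-r}\quad(r=b/a<\infty),\qquad
\ga\,\Pi_{>r}\,\ga^{-1}=\Pi_{>r+1}.
\end{equation}
Consequently,
\begin{equation}\label{T}
\cT P_\la=\ga_\la P_\la\quad\text{for}\quad
\cT=\si\,\Pi\,\ga\,\Pi^{-1}\si^{-1}=\si\,\Pi_{\le1}\,\ga\,\si^{-1}.
\end{equation}
Each matrix entry of $\cT$ is a finite sum. This operator is triangular, and for
$\eta<\la$
$$
\ep_\eta=\ga_\eta/\ga_\la=q^{(\la+\eta,\la-\eta)/2}\varrho^{\la-\eta}\ne1.
$$
Hence the coefficients of $P_\la$ are rational functions of $q$ and the $t_\al$.

Finally, let $f[\mu]=\sum_\eta f(\eta)\,q^{-(\eta,\mu)}\varrho^{-\eta}$ be the
value of $f\in\cE$ at $q^{-\mu-\rho_k}$. This sum converges in $K$ if
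$\ord f(\eta)$ is bounded below. Put
$$
\widetilde P_\la=\varrho^\la\,\si[\la]\,P_\la .
$$

\begin{theorem}\label{MAIN}
Let $\la,\mu,\pi\in P_+$.

(i) {\sf Invariance.} The series $P_\la$ is $W$-invariant. For real
$0<q,t_\al<1$, its coefficients are regular, and it converges absolutely when
all $|X^{\al_i}|$ are smaller than a positive constant independent of $\la$.
\smallskip

(ii) {\sf Difference operators.} The operators
$$
\cD_\pi=\Ad(\si\Pi)\bigl(m_\pi(Y)\bigr)=\sum_{\eta\le\pi}A_\eta(X)\,T_{-\eta}
$$
commute, preserve $\cE^W$ and satisfy $\cD_\pi P_\la=m_\pi[\la]P_\la$. They are
$W$-invariant in the following sense. The part of $A_\eta$ on any $\al_i$-string
is a monomial times a rational function of $X^{\al_i}$, and
$A_{s_i\eta}=s_i(A_\eta)$ string by string. The leading coefficient is
\begin{equation}\label{lead}
A_\pi=\varrho^{-\pi}\prod_{\al>0}
\frac{(t_\al X^\al;q_\al)_{(\pi,\al^\vee)}}{(X^\al;q_\al)_{(\pi,\al^\vee)}}.
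\end{equation}

(iii) {\sf Duality, evaluation and the Macdonald-Mehta identity.}
\begin{gather}
\widetilde P_\la[\mu]=\widetilde P_\mu[\la],\label{dual}\\
P_\la[0]=P_0[\la]\ \varrho^{-\la}\prod_{\al>0}
\frac{(t_\al\varrho^\al;q_\al)_{(\la,\al^\vee)}}
{(\varrho^\al;q_\al)_{(\la,\al^\vee)}},\label{eval}\\
\cT\bigl(\widetilde P_\la\widetilde P_\mu/\widetilde P_0\bigr)[0]
=\ga_\la\ga_\mu\,\widetilde P_\la[\mu].\label{mehta}
\end{gather}

(iv) {\sf Finite type.} For an irreducible finite root system, $P_\la$ is the
usual Macdonald polynomial with parameters $q_\al,t_\al$, and $\Xi(X,\La)$ is
the usual Harish-Chandra series with leading coefficient $1$.
\end{theorem}

\begin{proof}
{\sf Reduction to rank one.} Fix $i$. The elements $u=X^{\al_i/2}$ and
$v=Y^{\al_i/2}$ are as in Section 1, with parameters $q_{\al_i},t_{\al_i}$, and
$Z_{b/a}^{\al_i/2}=U_{a,b}$. Let $\si_i$ and $\Pi_i$ be the corresponding series
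$\si(x)$ and (\ref{Pi1}).

Let $\cS_i$ be generated by this copy of $\cS$ and by all $X^\eta,Y^\eta$ with
$(\eta,\al_i)=0$. It consists of difference operators whose coefficients are
rational along $\al_i$. They commute with $s_i$ and preserve the space of finite
$s_i$-invariant sums of $e^\eta$ with $(\eta,\al_i^\vee)\in\Z$.

Grade the monomials $X^\al Y^\be$ by the image of $(\al,\be)$ in
$(V/\Q\al_i)^2$. Call a series \emph{$i$-symmetric} if all its homogeneous
components lie in $\cS_i$. Such series form an algebra. An element of $\cE$
supported in $P$ is $s_i$-invariant exactly when each of its $\al_i$-strings is
a finite symmetric sum. So a bounded $i$-symmetric series with exponents in $P$
preserves these elements.

Let $f$ be such an $s_i$-invariant element. Each of its strings has the form
$X^\eta g(u+u^{-1})$, where $(\eta,\al_i)=0$ and $g$ is a polynomial. For any
slope $r$, consider
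\begin{equation}\label{fr}
f_r=\Ad\bigl(\si_i\,(\Pi_i)_{<r}\bigr)\bigl(f(Z_r)\bigr).
\end{equation}
The string contributes $Z_r^\eta\,g(D_r)$ to $f_r$. By Theorem \ref{A1}(ii),
$f_r$ is $i$-symmetric.

Write $\si=\si'\si_i$ and $\De=\De'\,\De_{\al_i}(X^{\al_i})$. The reflection
$s_i$ permutes the positive roots other than $\al_i$, and it preserves their
multiplicities and parameters. So $\si'$ and $\De'$ are $s_i$-invariant. Now
move all the factors of $\si\Pi$ that belong to $\al_i$ to the right, keeping
their order. In the notation (\ref{fr}), this gives
\begin{equation}\label{key}
\si\,\Pi=F_i\cdot\si_i\,\Pi_i,\qquad F_i=\si'\prod_{0<r<\infty}\De'_r .
\end{equation}
Only finitely many factors contribute to each homogeneous component of $F_i$,
and the component of degree zero is $1$. Hence $F_i^{\pm1}$ are $i$-symmetric.
They are bounded, because $(\si\Pi)^{\pm1}$ and $(\si_i\Pi_i)^{\pm1}$ are.

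By (\ref{rogers}), $\si_i\Pi_i(e^\la)$ is $s_i$-invariant. By (\ref{key}), so is
$P_\la$. Since $i$ was arbitrary, $P_\la\in\cE^W$. Every element of $\cE^W$ is
now a possibly infinite combination of the $P_\la$, so $\cT$ preserves $\cE^W$.

In the same way, $\cD_\pi=F_i\,(m_\pi)_\infty F_i^{-1}$ is $i$-symmetric for all
$i$, and it is bounded. This gives the invariance statements in (ii). The
commutativity and the eigenvalues are clear from the definition. Every term of
$\Pi^{\pm1}-1$ contains some $Y^\be$ with $\be>0$. Hence
$A_\pi T_{-\pi}=\si Y^{-\pi}\si^{-1}$, which is (\ref{lead}).
\smallskip

{\sf Convergence.} For rational $r\ge0$, put
$\psi_r=\ga_\la^{\,r}\,\ga^{-r}\,\Pi_{>r}(e^\la)$. Then $P_\la=\si\psi_0$ and
$\psi_r(\la)=1$. By (\ref{Zgamma}), $\psi_{r+1}=\psi_r$. Let $a_s$ be the
denominator of the slope $s$. The telescoping identity
$$
\Pi_{>r}=\Pi_{>r'}+\sum_{r<s\le r'}\bigl(\De(Z_s)-1\bigr)\Pi_{>s}
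$$
and (\ref{Zgamma}) give
\begin{equation}\label{duh}
\psi_r(\eta)=\ep_\eta^{\,r'-r}\,\psi_{r'}(\eta)+
\sum_{r<s\le r'}\ep_\eta^{\,s-r}\sum_{\be>0}d_\be\,\psi_s(\eta+a_s\be).
\end{equation}
Here $\be$ runs over $Q_+\setminus\{0\}$, and the sums are finite. For $r'=r+1$
and $\eta<\la$, we obtain
\begin{equation}\label{rec}
\psi_r(\eta)=\sum_{r<s\le r+1}\frac{\ep_\eta^{\,s-r}}{1-\ep_\eta}
\sum_{\be>0}d_\be\,\psi_s(\eta+a_s\be).
\end{equation}

Fix real $0<q,t_\al<1$. The root multiplicities grow at most exponentially with
the height, so the same holds for the coefficients of $\si$ and $\De$. Let
$M(\eta)$ be the supremum of $|P_\la(\eta)|$ and all $|\psi_r(\eta)|$. We show
by descending induction on $\eta<\la$ that these coefficients are regular and
that
\begin{equation}\label{maj}
M(\eta)\le\sum_{\be\in Q_+\setminus\{0\}}C^{\hgt\be}M(\eta+\be),
\end{equation}
where $C$ does not depend on $\la,\eta$.

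If $\eta$ is dominant, then $0<\ep_\eta\le\max_it_{\al_i}<1$. In this case use
(\ref{rec}) and $P_\la=\si\psi_0$. Otherwise $s_i\eta>\eta$ for some $i$, and
$P_\la(\eta)=P_\la(s_i\eta)$. Then $P_\la=\si\psi_0$ bounds
$\psi_0(\eta)=\psi_1(\eta)$. For $0<r<1$, apply (\ref{duh}) on $[r,1]$ if
$\ep_\eta\le1$. If $\ep_\eta>1$, apply it on $[0,r]$ and solve for
$\psi_r(\eta)$. In both cases the powers of $\ep_\eta$ that occur are at most
$1$. This proves (\ref{maj}).

Choose $C_1$ with $\sum_{\be\in Q_+\setminus\{0\}}(C/C_1)^{\hgt\be}\le1$. Then
$M(\la-\be)\le C_1^{\hgt\be}$ by induction, which completes (i).
\smallskip

{\sf Duality.} Let $f\in\cE$ have $\ord f(\eta)$ bounded below. Put
$$
\Pi^f=\Pi_{<1}\,\De(Z_1)f(Z_1)\,\Pi_{>1}=\sum c_{\al\be}X^\al Y^\be .
$$
It is fixed by $\varphi$, so $c_{\al\be}=c_{\be\al}$. It satisfies (\ref{bound})
up to an additive constant. By (\ref{Zgamma}) and (\ref{T}),
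$\cT(fP_\la)=\ga_\la\,\si\,\Pi^f(e^\la)$. Hence
$$
\ga_\la^{-1}\,\cT(f\widetilde P_\la)[\mu]=\si[\la]\,\si[\mu]\,q^{-(\la,\mu)}
\sum_{\al,\be}c_{\al\be}\,q^{(\al,\mu)+(\be,\la)}\varrho^{\al+\be}.
$$
The double series converges in $K$, and the right-hand side is symmetric in
$\la,\mu$. For $f=1$ this is (\ref{dual}), and (\ref{dual}) at $\mu=0$ is
(\ref{eval}). For general $f$ we obtain
$\cT(f\widetilde P_\la)[0]=\ga_\la\,\cT(f\widetilde P_0)[\la]$. The choice
$f=\widetilde P_\mu/\widetilde P_0$ gives (\ref{mehta}).
\smallskip

{\sf Finite type.} Here $P_0=1$ by (i). Let $\pi$ be the highest short root, and
regard (\ref{lead}) as a rational function. The Macdonald polynomials are
eigenfunctions of the operator
$$
\mathsf D=\sum_{w\pi\in W\pi}w(A_\pi)\,(T_{-w\pi}-1)+m_\pi[0],
$$
with eigenvalues $m_\pi[\la]$; see \cite[\S6]{Ma}.

By (ii), the set of $\eta$ with $A_\eta\ne0$ is $W$-stable and bounded above by
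$\pi$. So it lies in $W\pi\cup\{0\}$. Each $w(A_\pi)$ is a product of rational
functions of single variables $X^\al$, $\al>0$, and $s_i$ permutes the positive
roots other than $\al_i$. Hence applying $s_i$ string by string to the expansion
of $w(A_\pi)$ gives the expansion of $s_iw(A_\pi)$. By induction,
$A_{w\pi}=w(A_\pi)$.

Thus $\cD_\pi-\mathsf D$ is a multiplication operator. It annihilates $P_0=1$,
so it is zero. The relation $\mathsf D\,\si\Pi=\si\Pi\,m_\pi(Y)$ is the equation
that defines the Harish-Chandra series.

It remains to note that $m_\pi[\mu]\ne m_\pi[\la]$ for dominant $\mu<\la$.
Indeed, for $t_\al=1$ and $q=e^\hbar$, the coefficient of $\hbar^2$ in
$m_\pi[\la]$ is a fixed positive multiple of $(\la,\la)$, and
$(\mu,\mu)<(\la,\la)$. So $P_\la$ is the Macdonald polynomial.
\end{proof}

The proof of the invariance and of (iii) needs no special property of the
imaginary factors beyond their $W$-invariance and (\ref{bound}). In affine type
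these factors only multiply $P_\la$ by a series in $e^{-\delta}$ that depends on
the level, where $\delta$ is the primitive imaginary root.
\smallskip

{\sf An example.} Iterating (\ref{rec}) expresses each coefficient of $\Xi$ as a
finite sum whose length does not depend on $\La$. Take rank two with
$(\al_i,\al_i)=2$, $(\al_1,\al_2)=-m\le-1$ and all $t_\al=t$. Put
$$
\kappa=\frac{(1-t)(1-q/t)}{1-q},\qquad \ep_i=q^{-1}\La^{\al_i},\qquad
\ep=q^{m}\ep_1\ep_2 .
$$
The coefficient of $X^{\al_i}$ in $\Pi(X,\La)$ is $\kappa\ep_i/(1-\ep_i)$. That
of $X^{\al_1+\al_2}$ is
$$
\frac{\ep}{1-\ep}\Bigl(\kappa+\kappa^2
\Bigl(1+\frac{\ep_1}{1-\ep_1}+\frac{\ep_2}{1-\ep_2}\Bigr)\Bigr).
$$
For $A_2$ and $\la=\al_1+\al_2$ we have $m=1$ and $\ep_i=t$. After
multiplication by $\si$, this gives the familiar constant term
$(1-t)(2+q+t+2qt)/(1-qt^2)$ of $P_\la$.

\section{\sc Limits and the denominator}

For $\la\in P_+$, let $W_\la$ be its stabilizer. If $W_\la$ is finite, put
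$W_\la(t)=\sum_{w\in W_\la}\prod_{\al>0>w^{-1}\al}t_\al$.

\begin{theorem}\label{LIM}
Let $\la\in P_+$.

(i) {\sf Characters.} For $t_\al=q_\al$, the series $P_\la$ is the character of
the irreducible module of highest weight $\la$.
\smallskip

(ii) {\sf Hall-Littlewood functions.} The coefficients of $P_\la$ are regular at
$q=0$ and at $q=\infty$. If $W_\la$ is finite, then
\begin{equation}\label{HL}
P_\la\big|_{q=0}=\frac1{W_\la(t)}\sum_{w\in W}
w\Bigl(e^\la\prod_{\al>0}\frac{1-t_\al e^{-\al}}{1-e^{-\al}}\Bigr).
\end{equation}

(iii) {\sf Quiver varieties.} Let the Cartan matrix be symmetric and let all
$t_\al=t$. Let $\mathfrak M(\be,\la)$ be the smooth Nakajima variety with
dimension vector $\be$ and framing dimensions $(\la,\al_i)$. Denote its
dimension by $2d(\be,\la)$ and its Betti numbers by $b_j(\be,\la)$. Then
\begin{equation}\label{quiver}
\frac{P_\la}{P_0}\Big|_{t=0}=\sum_{\be\in Q_+}\sum_j
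b_{2j}(\be,\la)\,q^{d(\be,\la)-j}\,e^{\la-\be}.
\end{equation}

(iv) {\sf Jack functions.} Let $t_\al=q_\al^{k_\al}$ with $k_\al>0$, and let
$(\rho_k,\al_i^\vee)=k_{\al_i}$. The limit $J_\la=\lim_{q\to1}P_\la$ exists
coefficientwise. The series
$e^{\rho_k}\prod_{\al>0}(1-e^{-\al})^{k_\al}J_\la$ is an eigenfunction of the
Calogero-Sutherland operator
$$
\partial^2-\sum_{\al>0}
\frac{2\nu_\al k_\al(k_\al-1)\,e^{-\al}}{(1-e^{-\al})^2},
\qquad \partial^2e^\eta=(\eta,\eta)e^\eta,
$$
with eigenvalue $(\la+\rho_k,\la+\rho_k)$.
\end{theorem}

\begin{proof}
(i) Take $0<q<1$. The specialization exists by Theorem \ref{MAIN}(i). We have
$\De=1$, so $\cT=\si\ga\si^{-1}$ with $\si^{-1}=\prod_{\al>0}(1-e^{-\al})$. On
$\la-Q_+$, the eigenvalue $\ga_\eta$ is proportional to
$q^{-(\eta+\rho,\eta+\rho)/2}$. By the Weyl-Kac formula, the character is a
$W$-invariant eigenvector of $\cT$ with eigenvalue $\ga_\la$. If it differed
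from $P_\la$, a maximal weight $\eta$ of the difference would be dominant, with
$\eta<\la$ and $\ep_\eta=1$. But $\ep_\eta<1$ for such $\eta$.
\smallskip

(ii) By (\ref{sigma}) and (\ref{Delta}), the coefficients of $\si$ and $\De$ are
regular at $q=0,\infty$. So is $\ep_\eta^{\,\theta}/(1-\ep_\eta)$ for
$0<\theta\le1$, whatever the power of $q$ in $\ep_\eta$. The regularity follows
from (\ref{rec}).

Let $W_\la$ be finite and let $\eta=\la-\be<\la$ be dominant. The numbers
$(\la,\be)$ and $(\eta,\be)$ are nonnegative. If both vanished, $\be$ would be
an isotropic vector in the span of the roots of $W_\la$, which is impossible. So
$\ep_\eta\to0$ as $q\to0$, and $\psi_0(\eta)\to0$ by (\ref{rec}). Thus, at
$q=0$, the only dominant term of $\si^{-1}P_\la$ is $e^\la$. An element of
$\cE^W$ is determined by this property, as one sees from a maximal weight of the
difference of two such elements.

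The right-hand side of (\ref{HL}) belongs to $\cE^W$ \cite{Vi}: the terms for
$w$ and $s_iw$ add up to a series with finite symmetric $\al_i$-strings. It
equals $\si|_{q=0}/W_\la(t)$ times
$$
\sum_{w\in W}e^{w\la}\prod_{\al>0>w^{-1}\al}
\frac{t_\al-e^{-\al}}{1-t_\al e^{-\al}}.
$$
A weight $\eta$ of the $w$-th term satisfies $\eta\le\la\le w^{-1}\eta$. If
$\eta$ is dominant, then $w^{-1}\eta\le\eta$, so $\eta=\la$ and $w\in W_\la$.
Hence the right-hand side of (\ref{HL}) has the same property.
\smallskip

(iii) The matrix entries of $Z_{b/a}^\al$ contain the factor $t^{b\hgt\al}$. So
$\De_\al(Z^\al_{b/a})$ becomes $1$ at $t=0$, unless $b=1$ and $\al$ is simple.
In that case it becomes
$$
(qz;q)_\infty=\sum_{j\ge0}\frac{z^j}{(q^{-1};q^{-1})_j},\qquad
z=t^{-1}Z_{1/a}^\al .
$$
Apply these factors to $e^\la$ in the order $a=1,2,\dots$. We obtain
$\Pi(e^\la)|_{t=0}=e^\la N_\la$, where
$$
N_\la=\sum_{\be_1,\be_2,\dots\in Q_+}
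\frac{q^{\sum_a(\la,\be_a)-\frac12\sum_{a,a'}\min(a,a')(\be_a,\be_{a'})}}
{\prod_{a,i}(q^{-1};q^{-1})_{n_{ai}}}\;e^{-\sum_aa\be_a}
$$
and $\be_a=\sum_in_{ai}\al_i$. Hausel's formula \cite{Ha} states that
$e^\la N_\la/N_0$ is the right-hand side of (\ref{quiver}). There $n_{ai}$ is
the multiplicity of the part $a$ in the partition at the vertex $i$.
\smallskip

(iv) Put $q=e^{-\hbar}$. By (\ref{Delta}),
$$
\De_\al(z)=1+\hbar\,\nu_\al k_\al(1-k_\al)\frac z{1-z}+O(\hbar^2).
$$
Summing over the reduced fractions, we have
$$
\sum_{0<b/a\le1}\frac{z^a}{1-z^a}=\sum_{1\le l\le j}z^j=\frac z{(1-z)^2}.
$$
Hence $\Pi_{\le1}\ga=1+\hbar L+O(\hbar^2)$, where
$$
L\,e^\eta=\Bigl(\frac{(\eta,\eta)}2+(\eta,\rho_k)
+\sum_{\al>0}\frac{\nu_\al k_\al(1-k_\al)e^{-\al}}{(1-e^{-\al})^2}\Bigr)e^\eta .
$$
Also $\si\to\prod_{\al>0}(1-e^{-\al})^{-k_\al}$. So $(\cT-1)/\hbar$ has a limit.
It is triangular on the orbit sums $m_\eta$. Its diagonal entries for $\la$ and
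for a dominant $\eta<\la$ differ by
$\frac12(\la+\eta+2\rho_k,\la-\eta)>0$. Therefore the eigenvector $P_\la$ tends
to an eigenvector of the limit. Conjugation by $e^{\rho_k}$ gives the stated
operator.
\end{proof}

{\sf The affine denominator.} Consider the untwisted affine algebra of a root
system of type $A$, $D$ or $E$, with exponents $m_1,\dots,m_\ell$ and Coxeter
number $h=\hgt\delta$. Let all $t_\al=t$, and put $p=e^{-\delta}$.

\begin{theorem}\label{AFF}
Under these assumptions,
$$
P_0=\prod_{j=1}^{\ell}\ \prod_{a\ge1,\ b\ge0}
\frac{(p^at^{m_j+bh+1};q)_\infty\ (q\,p^at^{m_j+bh-1};q)_\infty}
{(p^at^{m_j+bh};q)_\infty\ (q\,p^at^{m_j+bh};q)_\infty}.
$$
For $\la$ of level $l=(\la,\delta)$, the factor $P_0[\la]$ in (\ref{eval}) is
this product at $p=q^lt^h$. So $P_\la[0]$ is an explicit product.
\end{theorem}

\begin{proof}
Let $\Log$ be the plethystic logarithm, with Adams operations raising all the
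variables, including $q$ and $t$, to powers. Put $E(t)=\sum_jt^{m_j}$ and
$\kappa=(1-t)(1-q/t)/(1-q)$. We must show that
\begin{equation}\label{logP}
\Log P_0=\kappa\ \frac{E(t)}{1-t^h}\ \frac p{1-p}.
\end{equation}

The dominant weights below $0$ are the $-n\delta$, so $P_0$ is a series in $p$.
On such series $\cT$ is triangular, with entries in $\Q(q)[t^{\pm1}]$ and
diagonal entries $t^{nh}$. Hence the coefficients of $P_0$ lie in
$\Q(q)\otimes\Q(t)$. The same holds for the coefficient $L_n$ of $p^n$ in
$(1-q)\Log P_0$.

We first show that $L_n$ is a Laurent polynomial in $q$. Call a power series
$F=\sum_{\mathbf n}F_{\mathbf n}z^{\mathbf n}$ in $z_1,\dots,z_N$ over $\Q(q)$
\emph{admissible} if $F_0=1$ and $(1-q)\Log F$ has coefficients in
$\Z[q^{\pm1}]$. By \cite[\S6.1, Theorem 9]{KS}, if $F$ is admissible and $B$ is
a quadratic form with integer coefficients, then
$\sum q^{B(\mathbf n)}F_{\mathbf n}z^{\mathbf n}$ is admissible.

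Up to any given degree, $\Pi$ is a finite ordered product of factors
$(q^{e_j}t^{f_j}Z_{b_j/a_j}^{\be_j};q)_\infty^{\pm1}$, where the $\be_j$ are
roots. The commutative product $\prod_j(q^{e_j}z_j;q)_\infty^{\pm1}$ is
admissible. To pass from it to $\Pi(X,\La)$, twist it by
$$
B(\mathbf n)=-\sum_ja_jb_j\frac{(\be_j,\be_j)}2\,n_j^2
-\sum_{j<j'}b_ja_{j'}(\be_j,\be_{j'})\,n_jn_{j'}
$$
and substitute $z_j=t^{f_j}X^{a_j\be_j}\La^{b_j\be_j}$. Thus
$(1-q)\Log\Xi(X,\La)$ has coefficients in $\Z[q^{\pm1},t^{\pm1}]$. Now set
$\La^\be=t^{\hgt\be}$, which is allowed by (\ref{bound}). We find that each
coefficient of the $t$-expansion of $L_n$ lies in $\Z[q^{\pm1}]$. Therefore
$L_n\in\Q(t)[q^{\pm1}]$.

By Theorem \ref{LIM}(ii), $\Log P_0$ is regular at $q=0$ and $q=\infty$. So
$L_n$ is a polynomial in $q$ of degree at most one. By Theorem \ref{LIM}(i), it
vanishes at $q=t$. It follows that $\kappa^{-1}\Log P_0$ does not depend on $q$,
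and it suffices to check (\ref{logP}) at $q=\infty$.

At this point $\kappa=t^{-1}-1$, $\si=1$ and
$\De=\prod_{\al>0}(1-X^\al)/(1-t^{-1}X^\al)$. Use (\ref{rec}) for $\la=0$. If
$\eta\notin\Z\delta$, then $(\eta,\eta)>0$, so $\ep_\eta\to0$ and
$\psi_r(\eta)\to0$. The remaining equations (\ref{rec}) are those obtained by
replacing $\De$ with its part $\De^0(p)=\sum_nd_{n\delta}\,p^n$. On series in
$p$, the operator $Z_{b/a}^\delta$ is multiplication by $p^at^{bh}$. Hence
$$
P_0\big|_{q=\infty}=\prod_{0<b/a<\infty}\De^0(p^at^{bh}).
$$
Macdonald's constant term identity, proved in this generality in \cite{Ch1},
takes the following form when the imaginary factors are included:
$$
\De^0(p)=\prod_{j=1}^\ell\prod_{n\ge1}
\frac{1-t^{-m_j}p^n}{1-t^{-m_j-1}p^n}.
$$
So $\Log\De^0(p)=(t^{-1}-1)E(t^{-1})\,p/(1-p)$. Finally,
$E(t^{-1})=t^{-h}E(t)$ and
$$
\sum_{0<b/a<\infty}\frac{p^at^{bh}}{1-p^at^{bh}}
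=\frac p{1-p}\ \frac{t^h}{1-t^h}.
$$
This gives (\ref{logP}) at $q=\infty$.
\end{proof}

The theorem evaluates $\Pi(1)=\si^{-1}P_0$ as a product, so it is a
$q,t$-analogue of the Macdonald-Kac denominator identity. There is a check at
$t=0$, a value which was not used in the proof. Only the exponent $1$
contributes there, and $P_0=\prod_{a\ge1}(qp^a;q)_\infty$. Hence
$$
N_0=\prod_{\al>0}(e^{-\al};q)_\infty\ \prod_{a\ge1}(qp^a;q)_\infty .
$$
This is Hua's formula \cite{Hu} for an affine quiver, whose Kac polynomials are
$1$ at the real roots and $q+\ell$ at the imaginary ones.

\renewcommand\refname{\sc References}
\end{document}
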